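\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bT{\mathbb{T}}
\def\bW{\mathbb{W}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cZ{\mathcal{Z}}
\def\fE{\mathfrak{E}}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\def\pp{\trianglerighteq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Complete Bose-Einstein condensation in a Fermi sea\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
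We study a three-dimensional continuum mixture of bosons and spin-balanced attractive fermions, with pair interactions that do not depend on the volume. For sufficiently weak boson couplings, we show that the bosons condense in every grand canonical ground state, uniformly in the size of the box and in the density of the fermions. If the boson repulsion has a positive Fourier transform, the condensate fraction tends to one as its strength tends to zero. The proof needs no spectral information about the fermions. It applies to a general class of reflection positive quantum environments.
\end{abstract}

\section{Introduction and main results}

Let $N$ bosons and $2N_F$ fermions, $N_F$ of each spin, move on the torus $\Lambda=\bR^3/(L\bZ)^3$, with $L\in\bN$. We are interested in the limit $L\to\infty$ at fixed interactions. The Hamilton operator is
\begin{equation}\label{eq:ham}
\begin{split}
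H_N={}&\sum_{i=1}^N(-\Delta_{x_i}-\mu)+\kappa\sum_{i<j}v(x_i-x_j)\\
&+h_\uparrow+h_\downarrow-g\sum_{j,k}v_a(y_j^\uparrow-y_k^\downarrow)+\lambda\sum_{i,j,s}w(x_i-y_j^s).
\end{split}
\end{equation}
It acts on functions that are symmetric in the $x_i$ and antisymmetric in the $y_j^s$ for each $s\in\{\uparrow,\downarrow\}$. The chemical potential $\mu>0$ is fixed. The potential $v\ge0$ is continuous, even and compactly supported, with $v(0)>0$. The operators $h_\uparrow,h_\downarrow$ are two copies of
\[
h=-m_F^{-1}\sum_{j=1}^{N_F}\Delta_{y_j}+\sum_{j<k}v_F(y_j-y_k),
\]
where $m_F>0$ and $v_F$ is an even potential with a hard core of some radius $r_F>0$, bounded outside the core. The core prevents the attractive fermions from collapsing. The number $N_F$ is arbitrary, as long as the cores fit in the box. Finally,
\[
v_a=\chi*\chi,\qquad w=\beta*\chi,
\]
for real, even, bounded and compactly supported functions $\chi,\beta$.

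Let $E=\min_{N\ge0}\inf\sigma(H_N)$. A \emph{ground state} is a normalized vector $\Psi$ with $H_N\Psi=E\Psi$ for some $N$. We write $\gamma_\Psi$ for its one-boson reduced density, with trace one, and $\ph_0=L^{-3/2}$.

For bosons alone, condensation in the Gross-Pitaevskii regime was proved in \cite{LS}. Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} then showed, for weak potentials, that only a bounded number of particles lie outside the condensate. These proofs, and their extensions to larger boxes \cite{F,J}, combine an energy estimate with the gap of the Laplacian, which closes as $L\to\infty$. The thermodynamic limit of the dilute gas was reached in the recent preprints \cite{O1,O2,O3}, which cover hard spheres, low positive temperatures and Bogoliubov's depletion formula. Their method rests on two facts: the Feynman-Kac weight is positive, and distant paths become independent once the remaining paths are frozen.

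Fermions put both facts in question. The ground state of (\ref{eq:ham}) changes sign. Moreover, integrating out a Fermi sea couples the boson paths over arbitrary distances in space and time. There is also a physical obstacle. Condensation requires that removing a boson at $x$, or at a distant point $y$, leaves the fermions in overlapping states. For static scatterers this fails, by the orthogonality catastrophe \cite{An}. Perturbation theory predicts that the condensate nevertheless survives \cite{VG}, and mixtures of Bose and Fermi superfluids have been observed \cite{FB}. The rigorous analysis in \cite{CMMP} concerns a scaling limit. We know of no earlier proof of condensation for a continuum Bose-Fermi mixture in the thermodynamic limit.

\begin{theorem}\label{thm:main}
There are constants $\kappa_0,c,C,L_0>0$, depending only on $v,\mu,\chi,\beta,r_F$, with the following property. If
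\[
0<\kappa\le\kappa_0,\qquad 0<g\le1,\qquad \lambda^2\le\kappa g,\qquad L\ge L_0,
\]
then, for every $N_F$, every ground state $\Psi$ of (\ref{eq:ham}) satisfies
\begin{equation}\label{eq:bec}
c\le\kappa N/L^3\le C\qquad\text{and}\qquad\langle\ph_0,\gamma_\Psi\ph_0\rangle\ge c.
\end{equation}
If in addition $\widehat v(k)=\int v(x)e^{-ik\cdot x}dx>0$ for all $k\in\bR^3$, then
\begin{equation}\label{eq:complete}
\kappa N/L^3\to\mu/\widehat v(0)\qquad\text{and}\qquad\langle\ph_0,\gamma_\Psi\ph_0\rangle\to1
\end{equation}
as $\kappa\to0$, uniformly in $L\ge L_0$, $N_F$, $g$, $\lambda$ and $\Psi$.
\end{theorem}

{\it Remarks:}
\begin{itemize}
\item[1)] In (\ref{eq:bec}) all couplings stay fixed while $L\to\infty$. The fermions may have any density up to close packing, and we do not need to know which phase they are in.
\item[2)] The functions $\chi,\beta$ need not be small. The theorem includes the weak coupling regime $\kappa=g=\lambda$. It also includes $g=1$, $\lambda=\sqrt\kappa$, where both the direct attraction and the attraction that Bogoliubov theory predicts the condensate to induce are of order one.
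\item[3)] An example with $\widehat v>0$ is $v(x)=(1-|x|)_+^2$.
\item[4)] The bosons are weakly coupled and dense, and their number is fixed through $\mu$. We do not treat the dilute limit, and we give no rate in (\ref{eq:complete}). The proof needs equally many fermions of each spin, and it does not allow repulsion between opposite spins. It also does not cover $g=0$ with a pair potential $w$; see, however, Corollary \ref{cor:ideal}.
\end{itemize}

Theorem \ref{thm:main} is a special case of a result on general environments. Let $\fE$ be the space of Hilbert-Schmidt operators on a separable Hilbert space, and let $\cP\subset\fE$ be the cone of non-negative operators. For a bounded operator $A$ on $\fE$, we write $A\pp0$ if $A\cP\subset\cP$. On $L^2_s(\Lambda^N;\fE)$ consider
\begin{equation}\label{eq:hamE}
H_N=\sum_{i=1}^N\big(-\Delta_{x_i}-\mu+U(x_i)\big)+\kappa\sum_{i<j}v(x_i-x_j)+H_\fE .
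\end{equation}
Let $\cZ=(\bZ/L\bZ)^3$, and let $|\cdot|$ denote the distance on the torus. We call the environment \emph{$(b,u)$-admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] $H_\fE$ is self-adjoint and bounded below, with compact resolvent. The operators $U(x)$ are self-adjoint and strongly measurable in $x$, with $\|U(x)\|\le u$.
\item[(A2)] There are self-adjoint operators $G_z\pp0$, $z\in\cZ$, with $\|G_z\|\le b$, such that $e^{-t(H_\fE+\sum_z\theta_zG_z)}\pp0$ for all $t>0$ and $\theta\in[0,1]^{\cZ}$.
\item[(A3)] For all $x\in\Lambda$, $z\in\cZ$ and $0<\theta\le1$,
\[
\theta G_z-U(x)+r(x,z,\theta)\pp0,\qquad\text{where}\quad r(x,z,\theta)=b\,e^{|x-z|}(1+\kappa/\theta).
\]
\end{itemize}
No locality or spectral property of $H_\fE$ is assumed. Ground states are defined as before.

\begin{theorem}\label{thm:gen}
Given $v,\mu,b$, there are $\kappa_0,c,C,L_0>0$ such that (\ref{eq:bec}) holds for every ground state of (\ref{eq:hamE}) whenever $0<\kappa\le\kappa_0$, $L\ge L_0$ and the environment is $(b,u)$-admissible with $u\le\mu/2$. If $\widehat v>0$, then (\ref{eq:complete}) holds as $\kappa,u\to0$, uniformly in $L\ge L_0$, in the environment and in $\Psi$.
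\end{theorem}

A second application concerns the ideal Fermi gas. Here the boson-fermion coupling need not be small.

\begin{cor}\label{cor:ideal}
Let $H_\fE$ be the kinetic energy of $N_F$ free fermions of each spin, and let
\[
U(x)=\lambda\Big(1-\prod_{j,s}f(x-y_j^s)\Big),
\]
with measurable $f:\Lambda\to[0,1]$ and $0\le\lambda\le\mu/2$. Then (\ref{eq:bec}) holds for small $\kappa$ and large $L$, with constants that do not depend on $N_F$, $f$ or $\lambda$.
\end{cor}

For example, each boson may pay the energy $\lambda$ whenever a fermion is within distance one of it.

Let us describe the proof. Lieb's spin reflection positivity \cite{L} turns the ground state into a $\cP$-valued function of the boson positions. This gives a positive weight for the boson paths, but a nonlocal one. The first new step removes the nonlocality exactly. Each boson borrows a share, of order $\kappa$, of the attraction between the fermions. By completing a square, its coupling to the fermions then becomes a sequence of positivity preserving kicks, which we call marks. The fermions see the path of a boson only at its marks, and in a short time window most bosons have none. The second new step (Lemma \ref{lm:aff}) bounds the condensate from below by a classical Hellinger affinity, conditioned on everything that the fermions see. This disposes of the overlap of the fermionic states. The third (Lemma \ref{lm:unfit}) shows, by operator estimates, that marked bosons are sparse.

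After these steps we follow the strategy of \cite{O1,O3}. We resample Brownian bridges, move a missing particle along a random route that avoids bad regions, and estimate a second moment. The use of such routes goes back to \cite{BPP,HM,AMMSS,GS,PS}. The version needed here is proved in Section \ref{sec:current}; no result of \cite{O1,O2,O3} is used.

From now on $n=1/\kappa\ge1$, and $c,C$ denote positive constants depending only on $v,\mu,b$, unless stated otherwise. We write $Q_z$ for the unit cell centered at $z\in\cZ$, and $N_z$ for the number of bosons in it. We also set $N(f)=\sum_if(x_i)$.

\section{Positivity and path integrals}\label{sec:pos}

We begin by checking that the two mixtures are admissible.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ideal}, given Theorem \ref{thm:gen}]
We view a fermionic wave function as the kernel $\Xi(y^\uparrow,y^\downarrow)$ of a Hilbert-Schmidt operator. If $A$ is bounded, real and self-adjoint, then $A\otimes A$ acts by $\Xi\mapsto A\Xi A$. Hence $A\otimes A\pp0$.

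For (\ref{eq:ham}), put $L_y=\sum_j\chi(y_j-y)$. Because of the hard core, $\|L_y\|$ is bounded in terms of $\chi$ and $r_F$. We have
\[
H_\fE=h\otimes1+1\otimes h-g\int L_y\otimes L_y\,dy,\qquad
U(x)=\lambda\int\beta(x-y)\,(L_y\otimes1+1\otimes L_y)\,dy .
\]
Thus (A1) holds with $u=O(\sqrt\kappa)$. Let $p_z(y)=c_0e^{-|y-z|}$, with $c_0>0$ so small that $\sum_zp_z\le1/2$ for all $L$, and set
\[
G_z=g\int p_z(y)\,L_y\otimes L_y\,dy .
\]
Then $H_\fE+\sum_z\theta_zG_z$ equals $h\otimes1+1\otimes h$ minus an operator that is $\pp0$. The Dyson series gives (A2). With $t(y)=\theta gp_z(y)$ and $A_y=t(y)L_y-\lambda\beta(x-y)$, we find
\[
\theta G_z-U(x)+\lambda^2\int\frac{\beta(x-y)^2}{t(y)}\,dy=\int\frac{A_y\otimes A_y}{t(y)}\,dy\pp0 .
\]
Since $\lambda^2\le\kappa g$, the scalar term is at most $be^{|x-z|}\kappa/\theta$ for a suitable $b$. This is (A3).

In the corollary, $U(x)=\lambda-\lambda A\otimes A$ with $A=\prod_jf(x-y_j)$. We take $G_z=0$ and $b=\mu/2$.
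\end{proof}

We now fix an admissible environment with $u\le\mu/2$. Since $v\ge0$ and $v(0)>0$, the bottom of the spectrum of $H_N$ tends to infinity with $N$, so ground states exist. We put $K=H_N-E$ and let it act on all of $L^2(\Lambda^N;\fE)$, without symmetry.

Let $\bW_X$ be the law of $N$ Brownian motions with generator $\Delta$, started at $X$. The Feynman-Kac formula reads
\begin{equation}\label{eq:FK}
(e^{-\tau K}\Phi)(X)=\int\bW_X(d\omega)\,e^{-\mathsf S(\omega)}\,T(\omega)\,\Phi(\omega(\tau)).
\end{equation}
Here $\mathsf S(\omega)=\kappa\sum_{i<j}\int_0^\tau v(\omega_i-\omega_j)\,ds-\tau(\mu N+E)$, and $T(\omega)$ is the time-ordered exponential of $-H_\fE-\sum_iU(\omega_i(s))$ over $[0,\tau]$.

We expand $T(\omega)$ in a way that depends on the endpoint $Y=\omega(\tau)$. Let $z_i$ be the cell containing $Y_i$, called the \emph{home cell} of particle $i$. Define
\[
\theta_i=\frac1{\max\{n,N_{z_i}(Y)\}},\qquad r_i(x)=r(x,z_i,\theta_i),\qquad M_i(x)=\theta_iG_{z_i}-U(x)+r_i(x),
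\]
and $\widetilde H=H_\fE+\sum_i\theta_iG_{z_i}$. The $\theta_i$ belonging to one cell add up to at most one. Hence $e^{-t\widetilde H}\pp0$ by (A2), and $M_i(x)\pp0$ by (A3). Since
\[
H_\fE+\sum_iU(x_i)=\widetilde H-\sum_iM_i(x_i)+\sum_ir_i(x_i),
\]
the Dyson series gives
\begin{equation}\label{eq:dyson}
\begin{split}
T(\omega)=e^{-\sum_i\int_0^\tau r_i(\omega_i)ds}\sum_{m\ge0}\ \sum_{i_1,\dots,i_m}\int_{0<s_1<\dots<s_m<\tau}ds\;
e^{-s_1\widetilde H}M_{i_1}(\xi_1)\,e^{-(s_2-s_1)\widetilde H}&\\
\cdots M_{i_m}(\xi_m)\,e^{-(\tau-s_m)\widetilde H}&,
\end{split}
\end{equation}
with $\xi_l=\omega_{i_l}(s_l)$. We call $(i_l,s_l,\xi_l)$ a \emph{mark} of particle $i_l$. Every term in (\ref{eq:dyson}) is $\pp0$. The same expansion shows that the propagator over any subinterval is $\pp0$.

The number of particles in the condensate is
\[
\cN_0(\Psi)=\frac N{L^3}\int dx\,dy\int_{\Lambda^{N-1}}dX\,\langle\Psi(x,X),\Psi(y,X)\rangle .
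\]

\begin{lemma}\label{lm:cone}
For every $N$, we have $K\ge0$ on $L^2(\Lambda^N;\fE)$. Moreover, it suffices to prove Theorem \ref{thm:gen} for ground states with values in $\cP$.
\end{lemma}

\begin{proof}
By (\ref{eq:FK}) and (\ref{eq:dyson}), $e^{-tK}$ preserves $\cP$-valued functions, and therefore also functions with Hermitian values. So each eigenvector has the form $\Psi_1+i\Psi_2$, where $\Psi_1,\Psi_2$ are Hermitian-valued eigenvectors or zero. The squared norm and $\cN_0$ are additive under this decomposition.

Let $\Psi$ be Hermitian-valued, with the lowest energy in $L^2(\Lambda^N;\fE)$. Split it pointwise into positive and negative parts, $\Psi=\Psi_+-\Psi_-$. Then $|\Psi|=\Psi_++\Psi_-$ has the same norm as $\Psi$, and
\[
\langle|\Psi|,e^{-tK}|\Psi|\rangle=\langle\Psi,e^{-tK}\Psi\rangle+4\langle\Psi_+,e^{-tK}\Psi_-\rangle .
\]
The last term is non-negative, so it vanishes. Consequently $|\Psi|$ and $\Psi_\pm$ lie in the lowest eigenspace. The symmetrization of $|\Psi|$ is not zero, which proves $K\ge0$.

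By (\ref{eq:FK}), $\langle\Psi_+(X),T(\omega)\Psi_-(Y)\rangle=0$ for almost all $X,Y$ and almost all bridges $\omega$ of duration $t$ between them. As $t\to0$, $T(\omega)\to1$ strongly, uniformly in $\omega$. Hence the essential values of $\Psi_+$ and of $\Psi_-$ span orthogonal subspaces of $\fE$. For a ground state this gives $\cN_0(\Psi)=\cN_0(\Psi_+)+\cN_0(\Psi_-)$.
\end{proof}

From now on $\Psi$ is a $\cP$-valued ground state and $0<\tau\le1$. Let $\sigma$ denote the endpoint $Y$ together with the list of marks. Let $\Xi(\sigma)\in\cP$ be the corresponding product of operators in (\ref{eq:dyson}), applied to $\Psi(Y)$. This vector depends on the paths only through $\sigma$. Integrating the scalar factors over the paths at fixed $\sigma$, we write $\Psi=e^{-\tau K}\Psi$ as
\begin{equation}\label{eq:psi}
\Psi(X)=\int d\sigma\,\psi(X,\sigma)\,\Xi(\sigma),\qquad\psi\ge0 .
\end{equation}
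Here $d\sigma$ is Lebesgue measure in the times and positions, and counting measure in the remaining variables. For a permutation $\pi$ of the particles, $\psi(\pi X,\pi\sigma)=\psi(X,\sigma)$ and $\Xi(\pi\sigma)=\Xi(\sigma)$.

We insert this expansion in both factors of $1=\int dX\langle\Psi(X),\Psi(X)\rangle$. Since
\[
W(\sigma^-,\sigma^+):=\langle\Xi(\sigma^-),\Xi(\sigma^+)\rangle\ge0,
\]
we obtain a probability measure $\bP$ on marked paths $\omega:[-\tau,\tau]\to\Lambda^N$. Each half is read outwards from time zero. It has its own endpoint $Y^\pm=\omega(\pm\tau)$, its own home cells and its own marks, collected in $\sigma^\pm$. The measure $\bP$ is invariant under time reversal. By (\ref{eq:FK}), $\omega(t)$ has density $\|\Psi\|^2$ for every $t$.

For finite measures $\nu,\nu'$, let $\cA(\nu,\nu')=\int\sqrt{d\nu\,d\nu'}$ be their Hellinger affinity. It is monotone in each argument and jointly concave. It does not decrease when the same Markov kernel is applied to both measures. Define measures $C_x$ on unordered configurations of $N-1$ points by
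\begin{equation}\label{eq:campbell}
\int dx\int C_x(dX)\,F(x,X)=\bE\Big[\sum_iF\big(\omega_i(0),\{\omega_j(0)\}_{j\ne i}\big)\,\Big|\,\sigma^-,\sigma^+\Big].
\end{equation}

\begin{lemma}\label{lm:aff}
We have $\displaystyle\cN_0(\Psi)\ge L^{-3}\int dx\,dy\;\bE\,\cA(C_x,C_y)$.
\end{lemma}

\begin{proof}
A superscript $s$ will denote symmetrization in the particle positions. As $\Psi$ is symmetric, we may replace $\psi$ by $\psi^s$ in (\ref{eq:psi}). We use the symmetry of $W$ and the inequality between arithmetic and geometric means. This yields
\begin{align*}
\langle\Psi(x,X),\Psi(y,X)\rangle
&=\int d\sigma\,d\sigma'\,W(\sigma,\sigma')\,\psi^s(x,X,\sigma)\,\psi^s(y,X,\sigma')\\
&\ge\int d\sigma\,d\sigma'\,W(\sigma,\sigma')\sqrt{p(x,X)\,p(y,X)},
\end{align*}
with $p=\psi^s(\cdot,\sigma)\psi^s(\cdot,\sigma')$. Put $q_{\sigma,\sigma'}=\psi(\cdot,\sigma)\psi(\cdot,\sigma')$. Then $p$ is the average of $q^s_{\sigma,\pi\sigma'}$ over all permutations $\pi$. The geometric mean is concave, and $W(\sigma,\sigma')\,d\sigma'$ is invariant under $\sigma'\mapsto\pi\sigma'$. So the inequality remains true with $q^s_{\sigma,\sigma'}$ in place of $p$. Finally, $Wq$ is the joint density of $(\sigma^-,\sigma^+,\omega(0))$ under $\bP$. Integrating over $X,x,y$ gives the claim.
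\end{proof}

\section{Free particles}\label{sec:free}

Divide $\Lambda$ into cubes $q_a$ of side $\ell$, where $1/\ell\in\bN$. The grid may be shifted arbitrarily. The cubes are the vertices of a discrete torus $\bT$ of side $L/\ell$. For an edge $e$ of $\bT$, let $q_e$ be the union of its two cubes.

We say that a random set of ``bad'' vertices is \emph{$\eps_1$-sparse} if, for every $S\subset\bT$,
\[
\bP(\text{all vertices of $S$ are bad})\le\eps_1^{|S|}.
\]
The next proposition contains everything that we need to know about $\bP$.

\begin{prop}\label{prop:free}
For small $\kappa$ and $L\ge L_0$, we have $1\le N\le CnL^3$. Moreover, for every $\eps>0$ there are $\tau,\ell,c_1>0$ such that the following holds for every $\eps_1>0$ and all sufficiently small $\kappa$. The choices depend only on $v,\mu,b$, on $\eps$ and, for $\kappa$, on $\eps_1$. After enlarging the probability space, some particles can be labelled by edges of $\bT$, and there is a $\sigma$-algebra $\cF$ with these properties.
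\begin{itemize}
\item[i)] The data $\sigma^\pm$, the labels, and the positions at time zero of the unlabelled particles are $\cF$-measurable. Given $\cF$, the positions at time zero of the labelled particles are independent, and a particle with label $e$ is uniform in $q_e$.
\item[ii)] Let $k_e$ be the number of particles with label $e$. The set of vertices that meet an edge with $k_e<c_1n$ is $\eps_1$-sparse.
\item[iii)] The expected number of unlabelled particles is at most $\eps nL^3$.
\end{itemize}
\end{prop}

Given integers $k_e\ge0$, put $k_e$ particles on each edge $e$, and send each of them independently to one of the two ends with equal probabilities. We call the resulting $m\in\bZ^{\bT}$ the \emph{occupation vector}. The second proposition says that the location of one additional particle cannot be read off from it.

\begin{prop}\label{prop:current}
For every $\eps>0$ there are $k\in\bN$ and $\eps_1>0$ with the following property. Let $\bT$ have side at least $100$. Let $(k_e)$ be random, and suppose that the set of vertices meeting an edge with $k_e\le k$ is $\eps_1$-sparse. Then for all $a,a'\in\bT$ there is a function $\vartheta(a,a')\in[0,1]$ of $(k_e)$ such that $\bE\,\vartheta(a,a')\ge1-\eps$ and
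\[
\cA\big(\mathrm{Law}(m+\delta_a),\mathrm{Law}(m+\delta_{a'})\big)\ge\vartheta(a,a').
\]
Here $(k_e)$ is held fixed, and $m$ is the occupation vector for any numbers $k_e'\ge k_e-1$.
\end{prop}

We prove these propositions in Sections \ref{sec:path} and \ref{sec:current}. Together with Lemma \ref{lm:aff}, they imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Fix $\eps>0$. Choose $k$ and $\eps_1\le\eps$ by Proposition \ref{prop:current}, and $\tau,\ell,c_1$ by Proposition \ref{prop:free}. Take $\kappa$ so small that Proposition \ref{prop:free} applies and $c_1n>k$.

If $k_e\ge1$, let $P_e$ be the law, given $\cF$, of the configuration at time zero with one particle of label $e$ removed. Set
\[
\nu_a=\frac12\sum_{e\ni a}k_eP_e,\qquad\overline m_a=\frac12\sum_{e\ni a}k_e .
\]
Keeping only labelled particles in the sum in (\ref{eq:campbell}), and using part i), we find
\[
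C_x\ge\ell^{-3}\,\bE[\nu_a\,|\,\sigma^-,\sigma^+]\qquad\text{for almost all }x\in q_a .
\]
By Lemma \ref{lm:aff} and concavity, $\cN_0(\Psi)\ge(\ell/L)^3\sum_{a,a'}\bE\,\cA(\nu_a,\nu_{a'})$.

Let $e\ni a$ and $e'\ni a'$ be distinct edges with $k_e,k_{e'}\ge1$. Let $m$ be the occupation vector with one particle removed from each of them. Under $P_e$, the numbers of labelled particles in the cubes are given by $m$ plus one particle at a random end of $e'$. Under $P_{e'}$, they are given by $m$ plus one particle at a random end of $e$. In both cases the configuration is obtained from these numbers by the same Markov kernel. Hence $\cA(P_e,P_{e'})\ge\vartheta^*_{aa'}$, where $\vartheta^*_{aa'}$ is the minimum of $\vartheta$ over the $49$ pairs of vertices equal or adjacent to $a$ and $a'$. The bound is trivial for $e=e'$. Using concavity once more, we obtain
\begin{equation}\label{eq:final}
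\cN_0(\Psi)\ge\frac{\ell^3}{L^3}\sum_{a,a'}\bE\Big[\sqrt{\overline m_a\overline m_{a'}}\;\vartheta^*_{aa'}\Big],\qquad\bE\,\vartheta^*_{aa'}\ge1-49\eps .
\end{equation}
By part ii), $\overline m_a\ge3c_1n$ with probability at least $1-\eps$. Taking $\eps=1/200$, we get $\cN_0(\Psi)\ge cnL^3$. Since $\cN_0(\Psi)\le N\le CnL^3$, this proves (\ref{eq:bec}).

Now assume $\widehat v>0$, and let $\eps$ be arbitrary. Put $\rho=\mu n/\widehat v(0)$ and $\varrho=\sum_i\delta_{x_i}-\rho$. Then
\[
\kappa\sum_{i<j}v(x_i-x_j)-\mu N=\frac\kappa2\langle\varrho,v*\varrho\rangle-\frac{\kappa v(0)N}2-\frac{\mu\rho L^3}2 .
\]
As a trial state we use $\lfloor\rho L^3\rfloor$ bosons in $\ph_0$, together with a ground state of $H_\fE$. This gives
\[
E\le\inf\sigma(H_\fE)-\mu\rho L^3/2+u\rho L^3+\mu .
\]
It follows that $\bE\langle\varrho,v*\varrho\rangle\le C(u+\kappa)n^2L^3$. Since $0<\widehat v\le\widehat v(0)$, we deduce
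\[
\bE\|v*\varrho\|_{L^1(\Lambda)}\le C(u+\kappa)^{1/2}nL^3 .
\]
Let $\phi=\ell^{-3}\one_{[0,\ell]^3}$. By Wiener's Tauberian theorem, there is $\phi_1\in L^1(\bR^3)$ with $\|\phi-\phi_1*v\|_1\le\eps$. Therefore $\bE\|\phi*\varrho\|_{L^1(\Lambda)}\le C\eps nL^3$ for small $u$ and $\kappa$. Averaging over shifts of the grid, we find a shift for which
\begin{equation}\label{eq:flat}
\sum_a\bE\,\big|N(\one_{q_a})-\rho\ell^3\big|\le C\eps nL^3 .
\end{equation}
We use this grid. In particular, $|N-\rho L^3|\le C\eps nL^3$.

Given $\cF$, the expected number of labelled particles in $q_a$ is $\overline m_a$. By Jensen's inequality, (\ref{eq:flat}) and part iii),
\[
\sum_a\bE\,(\rho\ell^3-\overline m_a)_+\le C\eps nL^3 .
\]
The expression in brackets in (\ref{eq:final}) is at least
\[
\rho\ell^3\vartheta^*_{aa'}-(\rho\ell^3-\overline m_a)_+-(\rho\ell^3-\overline m_{a'})_+ .
\]
Hence $\cN_0(\Psi)\ge(1-C\eps)\rho L^3$, which proves (\ref{eq:complete}).
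\end{proof}

\section{Analysis of the path measure}\label{sec:path}

Throughout this section, $L_0\ge100$ is so large that all balls appearing below embed in $\Lambda$.

\subsection{Preliminary results}

For a real Lipschitz function $F$ on $\Lambda^N$, we have
\begin{equation}\label{eq:agmon}
\langle e^F\Psi,Ke^F\Psi\rangle=\int|\nabla F|^2e^{2F}\|\Psi\|^2,\qquad
\|e^{-F}e^{-tK}e^F\|\le e^{t\|\nabla F\|_\infty^2}.
\end{equation}
Both relations hold because the real part of $e^{-F}Ke^F$ is $K-|\nabla F|^2$. The second is the bound of Davies \cite{D}. We first control the number of bosons in a family of cells, at a fixed time.

\begin{lemma}\label{lm:number}
There are $C_1,D_0,\delta>0$ such that, for small $\kappa$,
\begin{equation}\label{eq:upper}
\bE\exp\Big(\sum_z\theta_zN_z\Big)\le\exp\Big(C_1n\sum_z\theta_z\Big)\qquad\text{for all }\theta\in[0,1]^\cZ,
\end{equation}
and, for all $S\subset\cZ$,
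\begin{equation}\label{eq:lower}
\bP\big(\text{every ball }B(z,D_0),\ z\in S,\text{ contains fewer than $\delta n$ bosons}\big)\le e^{-\delta n|S|}.
\end{equation}
\end{lemma}

\begin{proof}
To prove (\ref{eq:upper}) we delete particles. Let $\theta\neq0$ and $f=\sum_z\theta_zp_z$, with $p_z$ as in Section \ref{sec:pos}. Then $0<f\le1/2$ and $|\nabla f|\le f$. For $I\subset\{1,\dots,N\}$, apply Lemma \ref{lm:cone} to the particles outside $I$. This gives
\[
K\ge-\frac{3\mu}2|I|+\frac\kappa2\sum_{i\in I}\sum_{j\ne i}v(x_i-x_j).
\]
We use the IMS formula for the partition of unity $\prod_{i\in I}f(x_i)^{1/2}\prod_{i\notin I}(1-f(x_i))^{1/2}$, indexed by $I$. The localization error is at most $N(f)/2$, and so
\[
K\ge\frac\kappa2\sum_{i\ne j}f(x_i)\,v(x_i-x_j)-CN(f)\ge c\kappa\frac{N(f)^2}{\int f}-CN(f).
\]
For the last step, divide $\Lambda$ into cubes of fixed size in which $v(x-y)\ge v(0)/2$. On each cube $f$ varies by a bounded factor, and the Cauchy-Schwarz inequality applies.

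Let $m(s)=\frac d{ds}\log\bE\,e^{sN(f)}$. We use (\ref{eq:agmon}) with $F=sN(f)/2$, for which $|\nabla F|^2\le s^2N(f)$. By Jensen's inequality,
\[
c\kappa\,m(s)^2\Big/\int f\le(C+s^2)\,m(s).
\]
Thus $m(s)\le Cn\sum_z\theta_z$ for $0\le s\le s_0:=e/c_0$. Since $s_0f\ge\theta_z$ on $Q_z$, integration in $s$ gives (\ref{eq:upper}).

To prove (\ref{eq:lower}) we add particles. Fix a normalized $\phi\in C_c^\infty(\bR^3)$ with $\|\nabla\phi\|^2\le\mu/8$. Fix also a smooth function $0\le\zeta\le1$, supported in a ball $B(0,D_0)$ and equal to one on the support of $v*|\phi|^2$. Let $f=\sum_{z\in S}\zeta(\cdot-z)^2$, so that $|\nabla f|^2\le Cf$.

To an arbitrary state, add $j=\lceil\delta_1n\rceil$ distinguishable particles in the orbital $\phi(\cdot-z)$, for each $z\in S$. The one-body energy of each new particle is at most $\mu/8-\mu+u\le-3\mu/8$. By Lemma \ref{lm:cone},
\[
0\le K-\frac{3\mu}8j|S|+C\kappa j^2|S|+C\kappa j\,N(f).
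\]
If $\delta_1$ is a small constant and $n\ge1/\delta_1$, it follows that $K+CN(f)\ge cn|S|$. Now apply (\ref{eq:agmon}) with $F=-sN(f)/2$. For some $\delta>0$, we obtain
\[
-\frac d{ds}\log\bE\,e^{-sN(f)}\ge2\delta n|S|\qquad\text{for }0\le s\le1 .
\]
Hence $\bE\,e^{-N(f)}\le e^{-2\delta n|S|}$. On the event in (\ref{eq:lower}) we have $N(f)\le\delta n|S|$, and Markov's inequality concludes the proof.
\end{proof}

In particular, $1\le N\le C_1nL^3$. Let $R$ be the range of $v$, and put $D=D_0+12$ and $B_z=B(z,3D+R)$. Let $\overline N_z$ be the sum of three terms: the number of bosons in $B_z$ at time $-\tau$, this number at time $\tau$, and its average over $[-\tau,\tau]$. By (\ref{eq:upper}) and Jensen's inequality, $\bE\exp(c\sum_{z\in S}\overline N_z)\le e^{Cn|S|}$. So there is $C_2\ge1$, independent of $\tau$, with
\begin{equation}\label{eq:dense}
\bP\big(\overline N_z>C_2n\text{ for all }z\in S\big)\le e^{-n|S|}.
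\end{equation}

\subsection{Analysis of the marks}

Consider the half $[0,\tau]$ of the path. We call a particle $i$ with $\omega_i(0)\in Q_\zeta$ \emph{unfit} in this half in either of two cases:
\begin{itemize}
\item[($\alpha$)] $\max_{0\le s\le\tau}|\omega_i(s)-\zeta|>|\omega_i(0)-\zeta|+1$;
\item[($\beta$)] ($\alpha$) fails, $i$ has a mark in this half, and $N_{z_i}(Y^+)\le C_2n$.
\end{itemize}
The definition for the other half is obtained by time reversal. Let $\mathsf U_S$ be the number of particles that are unfit in a given half and that lie in $\bigcup_{\zeta\in S}Q_\zeta$ at time zero.

\begin{lemma}\label{lm:unfit}
For small $\tau$ and all $S\subset\cZ$, we have $\bE\,e^{\mathsf U_S}\le e^{\eta n|S|}$. Here $\eta$ depends only on $\tau,v,\mu,b$, and $\eta\to0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
Let $\iota_i^\zeta$ indicate that $i$ is unfit and $\omega_i(0)\in Q_\zeta$. Then
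\begin{equation}\label{eq:expand}
e^{\mathsf U_S}\le\sum_{I\subset\{1,\dots,N\}}\ \sum_{\zeta\in S^I}2^{|I|}\prod_{i\in I}\iota_i^{\zeta_i}.
\end{equation}
Fix $I$ and $\zeta$, and put $d_i(s)=|\omega_i(s)-\zeta_i|$. For $j\ge0$ and $0\le l<2^j$, let $\Delta_{jl}d_i$ be the increment of $d_i$ over $[l2^{-j}\tau,(l+1)2^{-j}\tau]$. Every dyadic time can be reached from zero by at most one such interval of each length. Hence ($\alpha$) implies $\Delta_{jl}d_i>c_*2^{-j/4}$ for some $j,l$, where $c_*=1-2^{-1/4}$. Let $a_j=(2^j/\tau)^{1/2}$, and let $\mathsf m_i$ be the number of marks of $i$ in the half. As $d_i(0)\le1$ on $Q_{\zeta_i}$, we obtain
\begin{equation}\label{eq:iota}
\iota_i^{\zeta_i}\le\one_{Q_{\zeta_i}}(\omega_i(0))\,e^{1-d_i(\tau)}\,e^{d_i(\tau)-d_i(0)}
\Big[\sum_{j,l}e^{-c_*2^{j/4}/\sqrt\tau}\,e^{a_j\Delta_{jl}d_i}+\mathsf m_i\one_{(\beta)}\Big].
\end{equation}
We multiply these bounds over $i\in I$, expand the brackets, and take the expectation. The other half of the path integrates to $\Psi(\omega(0))$.

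Consider a factor $\mathsf m_i\one_{(\beta)}$. We may drop from $(\beta)$ the requirement that there is a mark, so that the indicator depends on the paths only. Summing (\ref{eq:dyson}) over all other marks, we see that $\mathsf m_i$ inserts $M_i(\omega_i(s))$ into $T(\omega)$, with $s$ integrated over $[0,\tau]$. The operator $M_i$ depends on the endpoint $Y^+$. To remove this dependence, set
\[
\overline M(x)=\kappa\sum_{|z-x|\le5}G_z-U(x)+be^5(1+C_2).
\]
Then $\|\overline M(x)\|\le C$, and $\overline M(x)\pp0$ by (A3). In case ($\beta$) we have $|\omega_i(s)-z_i|\le5$ and $1\le\kappa/\theta_i\le C_2$. Therefore $\overline M(\omega_i(s))-M_i(\omega_i(s))\pp0$. All propagators are $\pp0$, and $\Psi$ takes values in $\cP$. So we get an upper bound by replacing $M_i$ with $\overline M$ and then omitting the indicator.

By (\ref{eq:FK}), each resulting term is a matrix element between the vectors
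\[
\Psi_1=\prod_{i\in I}\one_{Q_{\zeta_i}}(x_i)\,\Psi\qquad\text{and}\qquad\Psi_2=\prod_{i\in I}e^{-|x_i-\zeta_i|}\,\Psi .
\]
The operator in between is a product of factors $\overline M(x_i)$ and $e^{-F}e^{-tK}e^F$, with $F=\sum_{i\in I}\alpha_i|x_i-\zeta_i|$. The coefficient $\alpha_i$ is a step function of time. It equals $1$, except on at most one dyadic interval, where it equals $1+a_j$. Thus $\int_0^\tau\alpha_i^2\le4$. By (\ref{eq:agmon}),
\[
\bE\prod_{i\in I}\iota_i^{\zeta_i}\le\eta_1^{|I|}\,\|\Psi_1\|\,\|\Psi_2\|,\qquad
\eta_1=e^5\Big(C\tau+\sum_{j\ge0}2^je^{-c_*2^{j/4}/\sqrt\tau}\Big).
\]
We insert this in (\ref{eq:expand}) and apply the Cauchy-Schwarz inequality to the sum over $I$ and $\zeta$. The result is
\[
\bE\,e^{\mathsf U_S}\le\Big[\bE\prod_{i=1}^N\Big(1+2\eta_1\sum_{\zeta\in S}\one_{Q_\zeta}(x_i)\Big)\Big]^{1/2}
\Big[\bE\prod_{i=1}^N\Big(1+2\eta_1\sum_{\zeta\in S}e^{-2|x_i-\zeta|}\Big)\Big]^{1/2}.
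\]
Both products are bounded by $\exp(\sum_z\theta_zN_z)$, with $\theta_z=C\eta_1\sum_{\zeta\in S}e^{-2|z-\zeta|}$. For small $\tau$ we have $\theta_z\le1$, and (\ref{eq:upper}) gives the claim with $\eta=C\eta_1$.
\end{proof}

\subsection{Decoupling of the bosons}

We call particle $i$ \emph{mobile} if it has no marks, if $|Y_i^+-Y_i^-|\le4$, and if its whole path stays in $B(Y_i^-,D)$. Paths with the last property are called confined.

Let $\cG_0$ be generated by $\sigma^\pm$, the set of mobile particles, and the paths of all other particles. The weight $W(\sigma^-,\sigma^+)$ is $\cG_0$-measurable. Hence, given $\cG_0$, the law of the mobile paths is proportional to
\[
\prod_i\mathsf b_i(d\omega_i)\,e^{-\Phi_i(\omega_i)}\prod_{i<j}e^{-V_{ij}},\qquad V_{ij}=\kappa\int_{-\tau}^\tau v(\omega_i-\omega_j)\,dt .
\]
Here $\mathsf b_i$ is the Brownian bridge measure from $Y_i^-$ to $Y_i^+$, restricted to confined paths. The function $\Phi_i\ge0$ is the sum of the integrals of $r_i$ over the two halves and of the interactions with the particles that are not mobile. The environment has disappeared from this formula.

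We have $0\le V_{ij}\le p:=2\tau\kappa\|v\|_\infty$, and $V_{ij}=0$ unless $|Y_i^--Y_j^-|\le2D+R$. Given the marked paths, join each mobile pair satisfying this condition by a \emph{bond}, independently, with probability $1-e^{V_{ij}-p}\le p$. If such a pair has no bond, it contributes the constant $e^{-p}$ to the joint weight.

Let $\cG_1$ be generated by $\cG_0$, the bonds, and the paths of the particles having a bond. Given $\cG_1$, the mobile particles without bonds are independent, with laws proportional to $e^{-\Phi_i}\mathsf b_i$.

Suppose that $\overline N_z\le C_2n$, and that particle $i$ lies in $B(z,D_0)$ at time zero and is unfit in neither half. Its path stays within distance $2$ of the center of its cell at time zero, and both home cells lie in $B_z$. So it has no marks and is mobile, with $Y_i^-\in B(z,D_0+3)$. Moreover, $r_i\le be^{D+5}(1+C_2)$ along every confined path, and all particles that can interact with such a path are in $B_z$. Hence
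\begin{equation}\label{eq:Phi}
\Phi_i\le C_3\tau\quad\text{on all confined paths},
\end{equation}
with a constant $C_3$ independent of $\tau$. We call a particle \emph{active} if it is mobile, has no bond, and satisfies (\ref{eq:Phi}). This property is $\cG_1$-measurable.

\begin{lemma}\label{lm:active}
Call a cell $z$ poor if fewer than $\delta n/2$ active particles have $Y_i^-\in B(z,D_0+3)$. If $\tau$ and $\kappa$ are small enough, then for all $S\subset\cZ$,
\[
\bP(\text{all cells of $S$ are poor})\le e^{-cn|S|}.
\]
The expected number of particles that are not active is at most $C(\tau+\eta+e^{-n/2})nL^3$.
\end{lemma}

\begin{proof}
By the discussion above, at least one of the following events occurs at a poor cell $z$.
\begin{itemize}
\item[(a)] $\overline N_z>C_2n$.
\item[(b)] $B(z,D_0)$ contains fewer than $\delta n$ particles at time zero.
\item[(c$^\pm$)] More than $\delta n/8$ of the particles in $B(z,D_0)$ at time zero are unfit in the half $\pm$.
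\item[(d)] $\overline N_z\le C_2n$, and more than $\delta n/8$ bonds have an end $i$ with $Y_i^-\in B(z,D_0+3)$.
\end{itemize}
We claim that each of these five events occurs at all cells of a given set $S$ with probability at most $e^{-cn|S|}$. For (a) and (b), this is (\ref{eq:dense}) and (\ref{eq:lower}). For (c$^\pm$), let $S'$ be the set of cells that meet the balls, so that $|S'|\le C|S|$. The event implies $\mathsf U_{S'}\ge cn|S|$, and Lemma \ref{lm:unfit} applies once $\eta$ is small.

For (d), condition on the marked paths. At most $(C_2n)^2|S|$ pairs can form the bonds in question. The number $Z$ of bonds among them satisfies
\[
\bE\,e^Z\le e^{2p(C_2n)^2|S|}=e^{C\tau n|S|},
\]
while the event implies $Z\ge cn|S|$. This proves the claim for small $\tau$.

If all cells of $S$ are poor, one of the five events occurs on at least a fifth of $S$. A union bound over the subsets of $S$ gives the first statement, for large $n$.

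For the second statement, consider the particles in $Q_z$ at time zero. The event (a) contributes at most $(\bE N_z^2)^{1/2}e^{-n/2}\le Cne^{-n/2}$ of them in expectation. By Lemma \ref{lm:unfit} and Jensen's inequality, the unfit particles contribute at most $2\eta n$ per cell. Any other particle that is not active has a bond, and these contribute at most $2p(C_2n)^2=C\tau n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:free}}

The bounds on $N$ were shown after Lemma \ref{lm:number}. Let $i$ be active, and let $f_i$ be the density of $\omega_i(0)$ given $\cG_1$. We identify $B(Y_i^-,D)$ with a ball in $\bR^3$. The midpoint of the free bridge has the Gaussian density $\gamma_i$ with mean $(Y_i^-+Y_i^+)/2$ and covariance $\tau$. If the midpoint lies in $B(Y_i^-,D-1)$, the free bridge is confined with probability at least $1-Ce^{-c/\tau}$. For small $\tau$, this is at least $e^{-\tau}$. Since $0\le\Phi_i\le C_3\tau$, we obtain
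\[
f_i\ge\underline f_i:=e^{-(C_3+1)\tau}\,\gamma_i\,\one_{B(Y_i^-,D-1)} .
\]
For every edge $e$ of $\bT$, put
\[
\pi_{ie}=\frac{\ell^3}3\inf_{q_e}\underline f_i .
\]
If $\omega_i(0)=x\in q_e$, give particle $i$ the label $e$ with probability $\pi_{ie}/(2\ell^3f_i(x))$. Each cube belongs to six edges, so these probabilities add up to at most one. We make the choices independently for different active particles, and leave all other particles unlabelled.

Given $\cG_1$, particle $i$ then receives the label $e$ with probability $\pi_{ie}$, and in that case $\omega_i(0)$ is uniform in $q_e$. Let $\cF$ be generated by $\cG_1$, the labels, and the positions at time zero of the unlabelled particles. The active particles are independent given $\cG_1$, so part i) holds.

There are three times as many edges as cubes. Thus $\sum_e\pi_{ie}$ is a Riemann sum for $\int\underline f_i$. If $\ell$ is small enough, depending only on $\tau$, it is at least $1-C\tau$. Together with Lemma \ref{lm:active}, this gives part iii), on choosing first $\tau$, then $\ell$, and then $\kappa$ small.

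To prove part ii), choose for each edge $e$ a unit cell $z(e)$ that meets $q_e$. Then $q_e\subset B(z(e),4)$. If $z(e)$ is not poor, at least $\delta n/2$ active particles have $q_e\subset B(Y_i^-,D-1)$. Hence
\begin{equation}\label{eq:mean}
\sum_i\pi_{ie}\ge4c_1n
\end{equation}
for some $c_1>0$ depending on $\tau$ and $\ell$. For any set $\mathcal S$ of edges,
\[
\bE\Big[e^{-\sum_{e\in\mathcal S}k_e}\,\Big|\,\cG_1\Big]=\prod_{i\text{ active}}\Big(1-(1-e^{-1})\sum_{e\in\mathcal S}\pi_{ie}\Big)\le\exp\Big(-\frac12\sum_{e\in\mathcal S}\sum_i\pi_{ie}\Big).
\]
So all edges of $\mathcal S$ satisfy both (\ref{eq:mean}) and $k_e<c_1n$ with probability at most $e^{-c_1n|\mathcal S|}$.

Suppose now that $k_e<c_1n$ for all $e\in\mathcal S$. Either half of these edges satisfy (\ref{eq:mean}), or at least $c\ell^3|\mathcal S|$ distinct cells $z(e)$ are poor. By Lemma \ref{lm:active} and a union bound over subsets, the probability is at most $(Ce^{-c'n})^{|\mathcal S|}$, where $c'>0$ depends on $\tau$ and $\ell$. Finally, if each vertex of $S\subset\bT$ meets an edge with $k_e<c_1n$, there are at most $6^{|S|}$ ways to choose these edges, and at least $|S|/2$ of them are distinct. Part ii) follows for small $\kappa$. \qed

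\section{Analysis of the occupation vector}\label{sec:current}

\subsection{Moving a particle along a route}

For two paths, $|\Gamma\cap\Gamma'|$ denotes the number of common vertices.

\begin{lemma}\label{lm:shift}
Let $m$ be the occupation vector for deterministic numbers $k_e'$, and let $k\ge2$. Let $\Gamma,\Gamma'$ be independent copies of a random self-avoiding path from $a$ to $a'$ that uses only edges with $k'_e\ge k$. Then
\[
\cA\big(\mathrm{Law}(m+\delta_a),\mathrm{Law}(m+\delta_{a'})\big)\ge\frac1{\mathsf K},\qquad
\mathsf K=\bE_{\Gamma,\Gamma'}\,(1-k^{-1/2})^{-|\Gamma\cap\Gamma'|}.
\]
\end{lemma}

\begin{proof}
Fix $\Gamma$ and orient it from $a$ to $a'$. On an edge of $\Gamma$, the number of particles sent to the forward end has the binomial law $\pi$ with parameters $k_e'$ and $1/2$. Since $\pi$ is unimodal,
\[
\sum_j\min\{\pi(j),\pi(j+1)\}=1-\max\pi\ge1-k^{-1/2}.
\]
Let $\pi^0(j)$ be the probability law proportional to $\min\{\pi(j),\pi(j+1)\}$, and let $\pi^1(j)=\pi^0(j-1)$. Both have density at most $(1-k^{-1/2})^{-1}$ with respect to $\pi$.

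Let $P$ be the joint law of all the binomial variables. For $s=0,1$, let $P^s_\Gamma$ be obtained from $P$ by replacing $\pi$ with $\pi^s$ on every edge of $\Gamma$. Raising the variables by one along $\Gamma$ changes $m$ by $\delta_{a'}-\delta_a$. So the law of $m+\delta_{a'}$ under $P_\Gamma^0$ equals the law of $m+\delta_a$ under $P_\Gamma^1$. Let $\mathsf q$ be the average of this common law over $\Gamma$.

Let $\mathsf p,\mathsf p'$ be the laws of $m+\delta_a$ and $m+\delta_{a'}$ under $P$. By independence of the edges,
\[
\int\frac{dP^s_\Gamma}{dP}\frac{dP^s_{\Gamma'}}{dP}\,dP\le(1-k^{-1/2})^{-|\Gamma\cap\Gamma'|}.
\]
We average over $\Gamma,\Gamma'$ and use that conditional expectation contracts $L^2$. This gives $\sum\mathsf q^2/\mathsf p\le\mathsf K$ and $\sum\mathsf q^2/\mathsf p'\le\mathsf K$. By H\"older's inequality,
\[
1=\sum\mathsf q\le\Big(\sum\frac{\mathsf q^2}{\mathsf p}\Big)^{1/4}\Big(\sum\frac{\mathsf q^2}{\mathsf p'}\Big)^{1/4}\Big(\sum\sqrt{\mathsf p\mathsf p'}\Big)^{1/2},
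\]
which is the claim.
\end{proof}

\subsection{Routes with few encounters}

The next lemma is where we use that the dimension is three. It is a variant of the unpredictable paths of \cite{BPP,HM}.

\begin{lemma}\label{lm:route}
There are absolute constants $t_0,C>0$ with the following property. For $a,a'\in\bZ^3$ with $J=|a-a'|_\infty\ge1$, there is a random nearest-neighbor path $\Gamma_0$ from $a$ to $a'$, contained in a fixed cube of side $3J/2+2$, such that two independent copies satisfy
\[
\bE\,e^{t_0\cI}\le C,\qquad\text{where}\quad\cI=\sum_{y\in\Gamma_0,\,y'\in\Gamma_0'}e^{-|y-y'|_\infty}.
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $a'-a=(J,\mathsf d)$, with $\mathsf d\in\bZ^2$. For $j\ge1$, let $h_j=2^{3j/4}/10$, and let $\Theta_j:[0,\infty)\to\bR^2$ interpolate linearly between values at the nodes $l2^j$, $l\ge0$. These values are independent and uniform in $[-h_j,h_j]^2$ if $l\ge1$ and $(l+1)2^j\le J$. They are zero otherwise.

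The sum $\Theta=\sum_j\Theta_j$ vanishes at $0$ and at $J$. It has a bounded Lipschitz constant, and $|\Theta|_\infty\le J/4$. We round the points
\[
a+\big(s,\;s\mathsf d/J+\Theta(s)\big),\qquad s=0,\dots,J,
\]
to the lattice, and join consecutive points one coordinate at a time. This defines $\Gamma_0$. By the Lipschitz bound,
\[
\cI\le C\sum_{s=0}^J\phi(s),\qquad\phi(s)=e^{-c|\Theta(s)-\Theta'(s)|}.
\]
We claim that, for $0=s_0\le s_1\le\dots\le s_m\le J/2$,
\begin{equation}\label{eq:kpoint}
\bE\prod_{i=1}^m\phi(s_i)\le\prod_{i=1}^mC(1+s_i-s_{i-1})^{-3/2}.
\end{equation}
We argue by induction on $m$. If $s_m-s_{m-1}<8$, we use $\phi\le1$. Otherwise choose $j\ge1$ with $4\cdot2^j\le s_m-s_{m-1}<8\cdot2^j$. The value of $\Theta_j$ at the node closest to $s_m$ is one of the random ones. It enters $\Theta(s_m)$ with a coefficient at least $1/2$, and it does not affect $\Theta(s_1),\dots,\Theta(s_{m-1})$. Integrating over this value bounds $\phi(s_m)$ by $Ch_j^{-2}$, which proves (\ref{eq:kpoint}).

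The right side of (\ref{eq:kpoint}) is summable in each gap. Expanding the exponential, we get, for small $t$,
\[
\bE\exp\Big(t\sum_{s\le J/2}\phi(s)\Big)\le\sum_{m\ge0}(Ct)^m\le2 .
\]
The same argument applies to $J=s_0\ge s_1\ge\dots\ge s_m\ge J/2$. The Cauchy-Schwarz inequality combines the two halves.
\end{proof}

\subsection{Proof of Proposition \ref{prop:current}}

For $a=a'$ we take $\vartheta=1$, so let $a\ne a'$. Let $L'\ge100$ be the side of $\bT$. Call a vertex bad if it meets an edge with $k_e\le k$, and good otherwise. We extend this notion periodically to $\bZ^3$, and lift $a,a'$ so that $|a-a'|_\infty\le L'/2$. In this subsection $C$ denotes absolute constants.

We use two kinds of connectivity. A \emph{component} is a maximal set of bad vertices connected by steps of $\ell^\infty$-length one. A \emph{cluster} is a maximal set of bad vertices connected by steps of $\ell^\infty$-length at most two. In either sense, at most $C^s$ connected sets of size $s$ contain a given vertex.

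Let $A$ be the event that all clusters in $\bT$ have fewer than $L'/100$ vertices, and that $a$ and $a'$ are good and can be joined to infinity by nearest-neighbor paths avoiding any given component. A component of size $s$ that contains or encloses $a$ meets the first $s+1$ vertices of a fixed coordinate ray from $a$. Sparseness therefore gives
\[
\bP(A^c)\le L'^3(C\eps_1)^{L'/100}+2\sum_{s\ge1}(s+1)(C\eps_1)^s .
\]
This tends to zero as $\eps_1\to0$, uniformly in $L'$.

We need the following theorem of Kesten, in the form given in \cite{T}. Let $\cC\subset\bZ^3$ be finite and connected by steps of $\ell^\infty$-length one. Let $\partial\cC$ be the set of vertices at $\ell^\infty$-distance one from $\cC$ that can be joined to infinity by a nearest-neighbor path avoiding $\cC$. Then $\partial\cC$ is connected by nearest-neighbor steps. If $\cC$ is a component, all vertices of $\partial\cC$ are good.

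On $A$, we turn the path $\Gamma_0$ of Lemma \ref{lm:route} into a good path. Follow $\Gamma_0$ until its next vertex lies in a component $\cC$. The current vertex is joined to $a$ outside $\cC$. The vertex following the last visit of $\Gamma_0$ to $\cC$ is joined to $a'$ outside $\cC$. So both belong to $\partial\cC$. We connect them within $\partial\cC$ and continue along $\Gamma_0$. Erasing loops at the end, we obtain a self-avoiding good path $\Gamma$ from $a$ to $a'$.

All these paths, and all clusters within distance one of $\Gamma_0$, lie in a fixed cube of side less than $L'$. This cube projects injectively to $\bT$.

Let $\Gamma,\Gamma'$ come from independent $\Gamma_0,\Gamma_0'$, with the same bad set. A vertex of $\Gamma\cap\Gamma'$ either lies in $\Gamma_0\cap\Gamma_0'$, or is within distance one of a cluster that is itself within distance one of both $\Gamma_0$ and $\Gamma_0'$. Writing $\sum^*$ for the sum over such clusters, we have
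\[
|\Gamma\cap\Gamma'|\le\cI+27\sum\nolimits^*_{\cC}|\cC| .
\]
Fix $\Gamma_0,\Gamma_0'$ and $0<t\le1$. Distinct clusters are disjoint, so sparseness gives
\[
\bE\Big[\one_A\,e^{27t\sum^*|\cC|}\Big]\le\prod_{\cC}\Big(1+(e^{27}\eps_1)^{|\cC|}\Big).
\]
The product runs over all sets that are connected in the second sense and lie within distance one of both paths. If such a set is within distance one of $y\in\Gamma_0$ and of $y'\in\Gamma_0'$, then $|\cC|\ge|y-y'|_\infty/2$. Hence the product is at most $e^{C\eps_1\cI}$ for small $\eps_1$.

On $A$, put $\mathsf K=\bE_{\Gamma,\Gamma'}\,e^{t|\Gamma\cap\Gamma'|}\ge1$. If $t+C\eps_1\le t_0$, then Lemma \ref{lm:route} and Jensen's inequality yield
\[
\bE[\one_A\mathsf K]\le\bE\,e^{(t+C\eps_1)\cI}\le C^{(t+C\eps_1)/t_0}.
\]
Choose $t$ and $\eps_1$ so small that $\bE[\one_A\mathsf K]\le1+\eps/3$ and $\bP(A)\ge1-\eps/3$. These choices do not depend on $k$. Then choose $k\ge2$ with $(1-k^{-1/2})^{-1}\le e^t$, and define $\vartheta(a,a')=\one_A/\mathsf K$.

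Every edge of a good path has $k_e'\ge k_e-1\ge k$, so Lemma \ref{lm:shift} gives the asserted bound on the affinity. Finally, $1/\mathsf K\ge2-\mathsf K$ implies
\[
\bE\,\vartheta(a,a')\ge2\bP(A)-\bE[\one_A\mathsf K]\ge1-\eps .
\]
This proves Proposition \ref{prop:current}. \qed

\end{document}
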